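\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,mathrsfs}
\usepackage[margin=27mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cB}{\overline{\mathbb B}}
\newcommand{\OO}{\mathscr O}
\newcommand{\PP}{\mathcal P}
\newcommand{\mass}{\mathfrak m}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

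\title[Periodic shears and the Haar form]{Periodic shears and the Haar form of \((\C^*)^n\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In every dimension \(n\), we show that all holomorphic automorphisms of \((\C^*)^n\) preserve the Haar form up to sign. This follows from a Koebe inequality for rationally convex balls that omit the coordinate hyperplanes. Its proof uses a three-circles estimate on the logarithmic cover and a reduction by periodic volume-preserving shears. The inequality also shows that a Runge Fatou--Bieberbach domain in \(\C^n\) cannot omit all the coordinate hyperplanes. In particular, \((\C^*)^n\) never has the density property.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A complex manifold has the \emph{density property} if its complete holomorphic vector fields generate a Lie algebra that is dense, in the compact-open topology, in the Lie algebra of all holomorphic vector fields \cite{Var01}. Anders\'en and Lempert established this for \(\C^n\), \(n\geq2\) \cite{AL92}. By Kaliman and Kutzschebauch, it holds for every connected affine homogeneous space of a linear algebraic group other than \(\C\) and the tori \cite{KK17}. The case of \(X=(\C^*)^n\), \(n\geq2\), is \cite[Problem~2.9]{FK22}. The conjecture recorded there is that the answer is negative, and more precisely that every holomorphic automorphism of \(X\) preserves, up to sign, the Haar form
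\[
\omega=\frac{\dd w_1}{w_1}\wedge\cdots\wedge\frac{\dd w_n}{w_n}.
\]

Previous results concern special classes of maps. Extending work of Peschl, Nishimura determined the injective self-maps of \(\C^2\) that preserve both axes and have constant Jacobian \cite{Nis86}. Anders\'en described the complete algebraic vector fields on \(X\), all of which preserve \(\omega\) \cite{And00}, and Varolin proved the volume density property of \((X,\omega)\) \cite[Corollary~4.5]{Var01}. A related question of Rosay and Rudin is whether a Fatou--Bieberbach domain in \(\C^2\) can omit both axes \cite{RR88}; one line can be omitted \cite{Nis84,Wol08}. We prove the conjecture for all \(n\), with no growth or other restriction on the automorphism. We also answer the \(n\)-dimensional form of the question of Rosay and Rudin for Runge domains.

Both results come from one inequality. Let \(\B_r\) be the open Euclidean ball of radius \(r\) about the origin. A compact set \(K\subset\C^n\) is \emph{rationally convex} if every point outside \(K\) is a zero of a polynomial having no zero on \(K\).

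\begin{theorem}\label{thm:koebe}
For every \(n\geq1\) there is a constant \(C_n\) with the following property. Let \(f\) be an injective holomorphic map from a neighborhood of \(\cB_1\subset\C^n\) into \(X=(\C^*)^n\), and suppose that \(f(\cB_1)\) is rationally convex. Then
\begin{equation}\label{eq:koebe}
|\det Df(0)|\leq C_n\,|f_1(0)\cdots f_n(0)|.
\end{equation}
\end{theorem}

For \(n=1\), this is Koebe's theorem, and the convexity hypothesis is automatic. For \(n\geq2\), that hypothesis is needed. Let
\[
q:\C^n\longrightarrow X,\qquad q(z)=(e^{\ii z_1},\ldots,e^{\ii z_n}),
\]
be the logarithmic covering. The maps \(\zeta\mapsto q(R\zeta_1,\ii R\zeta_1+\zeta_2,\zeta_3,\ldots,\zeta_n)\), which follow Serre's fibration of \((\C^*)^2\) over an elliptic curve, are injective on \(\B_2\) and violate \eqref{eq:koebe} for large \(R\).

The applications are as follows. A domain \(\Omega\) in a complex manifold \(Z\) is \emph{Runge} in \(Z\) if \(\OO(Z)\) is dense in \(\OO(\Omega)\).

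\begin{theorem}\label{thm:main}
Let \(n\geq2\) and \(X=(\C^*)^n\).
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=2pt]
\item Every holomorphic automorphism \(\Phi\) of \(X\) satisfies \(\Phi^*\omega=\pm\omega\). So does every injective holomorphic map \(\Phi:X\to X\) whose image is Runge in \(X\).
\item Every complete holomorphic vector field on \(X\) has zero divergence with respect to \(\omega\).
\item No Runge domain in \(X\) is biholomorphic to \(\C^n\).
\end{enumerate}
In particular, \(X\) does not have the density property.
\end{theorem}

Part~(iii) makes no assertion about non-Runge domains. It does cover all attracting basins of automorphisms of \(\C^n\) (Corollary~\ref{cor:FB}).

A related construction is the periodic transport of Du, Guo, Wang and Xie \cite{DGWX26}, devised to construct Oka complements. They work on the logarithmic cover, where a tube is compact modulo the periods, so that an estimate on one period box holds along all real translations. They then bring a configuration into a standard position by periodic volume-preserving shears. Their argument avoids the density property, because its one contraction is performed on the cover. We also use periodicity and volume-preserving shears, here to obtain rigidity: a rationally convex ball is transported into a tube of universal width, with no change in the modulus of its Jacobian. No result of \cite{DGWX26} is needed as an input. One consequence is that their contraction cannot be replaced by an equivariant one (Corollary~\ref{cor:equivariant}).

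Suppose that the lifted ball lies in a tube of width \(M\). A periodic plurisubharmonic function that is nearly pluriharmonic on the ball remains so on very small translates of the ball. Real translations longer than a period give nothing new. Lemma~\ref{lem:propagation} interpolates between these facts by Hadamard's three-circles principle. The outcome is that either the rational hull contains a noncontractible circle, or some coordinate can be almost cancelled by a difference of plurisubharmonic functions of the smaller coordinates. These functions come from Kiselman's minimum principle \cite{Kis78}.

Lemma~\ref{lem:polynomials} converts such a cancellation into a rational shear. It is a quantitative periodic version of the construction of Duval and Sibony, who used H\"ormander's estimates to produce hypersurfaces from positive closed currents \cite{DS95}; see also \cite{Gue99}. The shears are birational analogues of those in \cite{And00,DGWX26}. They preserve rational convexity, which is why Theorem~\ref{thm:koebe} is formulated for that class. Finitely many of them reduce the width from \(M\) to roughly \(\log M\), and the losses of radius are summable under iteration.

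Section~\ref{sec:prelim} collects the preliminary estimates. Sections~\ref{sec:propagation} and~\ref{sec:reduction} contain the three-circles argument and the reduction, and together prove Theorem~\ref{thm:koebe}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:applications}.

\section{Plurisubharmonic estimates and rational shears}\label{sec:prelim}

Unless stated otherwise, \(c\) and \(C\) denote positive constants depending only on \(n\), which may change from line to line. All complex vector spaces have dimension at most \(2n\). Subharmonic functions are not identically \(-\infty\), except where this is expressly allowed.

\subsection{Riesz masses and regularization}

For a subharmonic function \(u\) on a domain in \(\C^k\), let \(\sigma_u(z,s)\) be the mass of \(\Delta u\) on the ball \(\B(z,s)\), and put \(\mass_r(u)=\sigma_u(0,r)\). Fix a smooth radial probability density \(\chi\) that is positive exactly on \(\B_1\), and write
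\[
u^{(s)}(z)=\int u(z+sa)\chi(a)\,\dd a.
\]
The mean of \(u\) on \(\partial\B(z,s)\) has derivative \(cs^{1-2k}\sigma_u(z,s)\) in \(s\). Hence \(u^{(s)}\geq u\) increases with \(s\), and for \(0<s'\leq s\leq C\),
\begin{equation}\label{eq:jensen}
u^{(4s)}(z)-u^{(s)}(z)\geq c\,\sigma_u(z,s),\qquad
u^{(s)}(z)-u^{(s')}(z)\leq C(s')^{-2k}\sigma_u(z,s).
\end{equation}
If \(u,u'\) are subharmonic on \(\B_r\), integration against a cutoff function gives
\begin{equation}\label{eq:cutoff}
\mass_{r-d}(u)\leq\mass_r(u')+Cd^{-2}\norm{u-u'}_{L^1(\B_r)}.
\end{equation}
If \(v\geq0\) is superharmonic on \(\B_r\), \(1/3\leq r\leq1\), then
\begin{equation}\label{eq:harnack}
v(\zeta)\geq c\,(r-|\zeta|)\int_{\B_r}v.
\end{equation}
For harmonic \(v\), this is Harnack's inequality. The general case follows by Riesz decomposition, since the Green function satisfies \(G(x,y)\geq c(r-|x|)(r-|y|)\) and \(\int G(x,y)\,\dd x\leq C(r-|y|)\).

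\begin{lemma}\label{lem:local}
If \(u\) is plurisubharmonic on \(\B(a,s)\subset\C^k\), there is a holomorphic function \(g\) on \(\B(a,s/2)\) such that
\[
\norm{u-\re g}_{L^1(\B(a,s/2))}\leq Cs^2\sigma_u(a,s),\qquad
\sup_{\B(a,s/4)}(u-\re g)\leq Cs^{2-2k}\sigma_u(a,s).
\]
\end{lemma}

\begin{proof}
By scaling, take \(a=0\), \(s=1\), and put \(\sigma=\sigma_u(0,1)\). On \(\B_{3/4}\), the \(L^1\) norm of \(u^{(1/8)}-u\) is at most \(C\sigma\). The coefficients of \(\dd\dd^cu^{(1/8)}\) are also at most \(C\sigma\) there, because a positive current is dominated by its trace. The Poincar\'e homotopy formula and the \(L^2\) estimate for \(\bar\partial\) on a ball give a real function \(v\) with \(\dd\dd^cv=\dd\dd^cu^{(1/8)}\) and \(\norm{v}_{L^2(\B_{3/4})}\leq C\sigma\). Take \(\re g=u^{(1/8)}-v\). The second estimate follows from the first by the submean inequality.
\end{proof}

\subsection{Rational convexity}

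A function holomorphic near a rationally convex compact set is a uniform limit on that set of rational functions whose denominators have no zero there \cite{Sto07}.

\begin{lemma}\label{lem:rational}
Every \(\OO(X)\)-convex compact set \(K\subset X\) is rationally convex. If \(f\) is injective and holomorphic near \(\cB_r\subset\C^n\), with values in \(\C^n\), and \(f(\cB_r)\) is rationally convex, then \(f(E)\) is rationally convex for every polynomially convex compact set \(E\subset\cB_r\).
\end{lemma}

\begin{proof}
For \(x\in X\setminus K\), choose a Laurent polynomial \(R\) with \(|R(x)|>\max_K|R|\), and use the numerator of \(R-R(x)\). For \(x\notin X\), use \(w_1\cdots w_n\). In the second assertion, only the points \(x=f(\zeta)\), \(\zeta\in\cB_r\setminus E\), need consideration. Choose a polynomial \(P\) with \(|P(\zeta)|>\max_E|P|\), approximate \(P\circ f^{-1}\) on \(f(\cB_r)\) by a rational function \(R\), and again use the numerator of \(R-R(x)\).
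\end{proof}

\subsection{Admissible balls and their moves}\label{subsec:moves}

An \emph{admissible ball} of radius \(r\in[1/2,1]\) is a holomorphic map \(\psi\) from a neighborhood of \(\cB_r\subset\C^n\) to \(\C^n\) such that \(q\circ\psi\) is injective, \(q(\psi(\cB_r))\) is rationally convex, and \(|\det D\psi(0)|\geq1\). By Lemma~\ref{lem:rational}, the radius may be decreased. The maps \(\psi_{\leq k}=(\psi_1,\ldots,\psi_k)\) are submersions. The \emph{size} of a holomorphic map \(\alpha\) on \(\B_r\) is \(\sup_{\B_r}|\im\alpha|\).

We identify functions on \((\C^*)^k\) with \(2\pi\Z^k\)-periodic functions on \(\C^k\), through \(w_j=e^{\ii z_j}\). Let \(\PP_k\) be the cone of periodic plurisubharmonic functions \(p\) on \(\C^k\) for which \(p(z)/(1+|\im z|)\) is bounded above; \(\PP_0=\R\). A \emph{unit} for \(\psi_{\leq k}\) on \(\cB_r\) is a quotient of two polynomials in \(w_1,\ldots,w_k\), neither of which vanishes on \(q(\psi(\cB_r))\).

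Let \(0\leq l<k\leq n\) and \(m=k-l\), and write \(\psi_{\leq k}=(\beta,\gamma)\) with \(\beta=\psi_{\leq l}\). A \emph{move} changes \(\gamma\) in one of the following ways and keeps the other coordinates. A \emph{monomial move} multiplies \(\gamma\) by a matrix in \(\mathrm{GL}_m(\Z)\). A \emph{shear} replaces \(\gamma_j\) by
\begin{equation}\label{eq:shear}
\gamma_j-\ii\log(h_j\circ\beta),\qquad j=1,\ldots,m,
\end{equation}
where \(h_j=P_j/Q_j\) are units for \(\beta\) on \(\cB_r\). On \(X\), the shear is \(w_{l+j}\mapsto w_{l+j}h_j\). Put \(P=\prod_jP_jQ_j\) for a shear, and \(P=1\) for a monomial move. In both cases the move is induced by an algebraic automorphism \(\Phi\) of \(X\setminus\{P=0\}\), which also acts on the first \(k\) coordinates alone.

\begin{lemma}\label{lem:moves}
A move takes an admissible ball \(\psi\) to an admissible ball \(\psi'\) with \(|\det D\psi'|=|\det D\psi|\). Units for \(\psi'_{\leq k}\) pull back under \(\Phi\) to units for \(\psi_{\leq k}\). For \(p\in\PP_k\) and every sufficiently large real \(a\), there is \(p'\in\PP_k\) with
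\begin{equation}\label{eq:transform}
p'\circ\Phi=p+a\log|P|.
\end{equation}
\end{lemma}

\begin{proof}
The assertion on the Jacobian is immediate. The composition of a polynomial with \(\Phi\) or \(\Phi^{-1}\) is a polynomial divided by a power of \(w_1\cdots w_nP\), and the latter polynomial vanishes precisely off the domain of \(\Phi\). This gives rational convexity, and the same remark in \(k\) variables gives the assertion on units. With constants depending on \(p\) and \(\Phi\), each factor \(S\) of \(P\) satisfies \(\bigl|\log|S|\bigr|\leq C(1+|\im z|)-\log|S|\). Hence \(p\circ\Phi^{-1}+a\log|P|\) is bounded above by a multiple of \(1+|\im z|\) for large \(a\). It therefore extends plurisubharmonically across \(\{P=0\}\).
\end{proof}

We call \(p'\) a \emph{transform} of \(p\), and use the same word after several moves. The functions \(p'\circ\psi'_{\leq k}\) and \(p\circ\psi_{\leq k}\) have the same Laplacian. Two functions are always transformed with the same \(a\), so that the pullback of their difference does not change.

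\section{Propagation along the periods}\label{sec:propagation}

Let \(0<d<1/10\) and \(1/2+5d\leq r\leq1\). A holomorphic submersion \(\alpha\) from a neighborhood of \(\cB_r\) to \(\C^k\) is \emph{\(\epsilon\)-thick}, \(0<\epsilon\leq1/2\), if
\begin{equation}\label{eq:thick}
\norm{(p*\lambda-p)\circ\alpha}_{L^1(\B_{r-d})}\leq Cd^2\,\mass_r(p\circ\alpha)
\end{equation}
for every plurisubharmonic function \(p\) on \(\C^k\) and every probability measure \(\lambda\) on \(\cB_\epsilon\subset\C^k\) that is invariant under multiplication by unimodular scalars. Here \(C\) is the constant obtained in Lemma~\ref{lem:thick} below.

Write \(\alpha=(\beta,\gamma)\) with values in \(\C^l\times\C^m\). For \(\xi\in\R^m\), set
\begin{equation}\label{eq:seminorm}
\norm{\xi}_\alpha=\inf_{p_1,p_2\in\PP_l}\Bigl\{\norm{\xi\cdot\im\gamma-(p_1-p_2)\circ\beta}_{L^1(\B_{r-4d})}+\mass_{r-4d}\bigl((p_1+p_2)\circ\beta\bigr)\Bigr\}.
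\end{equation}
This is a seminorm. It measures the part of \(\xi\cdot\im\gamma\) that cannot be cancelled by potentials on the base. For \(p\in\PP_k\), let \(\bar p\) be the average of \(p\) over the real translations of the last \(m\) variables. Given \(\mu_1,\ldots,\mu_m>0\), put
\begin{equation}\label{eq:hat}
\widehat\alpha(\zeta,\eta)=\bigl(\beta(\zeta),\ \gamma(\zeta)+d^4(\mu_1\eta_1,\ldots,\mu_m\eta_m)\bigr),\qquad\eta\in\C^m.
\end{equation}
Masses of functions of \((\zeta,\eta)\) are taken on balls in \(\C^{n+m}\).

\begin{lemma}\label{lem:propagation}
Let \(\alpha=(\beta,\gamma)\) be \(\epsilon\)-thick on \(\cB_r\subset\C^n\), with \(m\geq1\). Suppose that
\begin{equation}\label{eq:wide}
\norm{\xi}_\alpha\geq c_0\max_j\mu_j|\xi_j|\quad(\xi\in\R^m),\qquad
\min_j\mu_j\geq d^{-4}\log^2(1/\epsilon).
\end{equation}
If \(d\) is sufficiently small, then
\[
\mass_{r-5d}(\bar p\circ\widehat\alpha)\leq Cd^{-2}\mass_r(p\circ\alpha)\qquad(p\in\PP_k).
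\]
The constant and the bound on \(d\) depend only on \(n\) and \(c_0>0\).
\end{lemma}

Before giving the proof, we show that the coordinates of an admissible ball are thick.

\subsection{Small translations}

\begin{lemma}\label{lem:thick}
Let \(\alpha\) be a holomorphic submersion from a neighborhood of \(\cB_r\subset\C^{n'}\) to \(\C^k\), of size at most \(L\), where \(L\geq1/d\). Suppose that a \(k\times k\) minor \(F\) of \(D\alpha\) satisfies \(\sup_{\B_{1/4}}|F|\geq1/L\). Then \(\alpha\) is \(\epsilon\)-thick, where \(\log(1/\epsilon)=d^{-C}\log L\).
\end{lemma}

\begin{proof}
On \(\B_{r-d/4}\), the first and second derivatives of \(\alpha\), and \(F\), are bounded by \(L^C\). By \eqref{eq:harnack}, the integral of \(\log(L^C/|F|)\) over this ball is at most \(C\log L\). Fix \(\zeta_0\in\B_{r-d}\). Some point of \(\B(\zeta_0,d/100)\) then satisfies \(\log|F|\geq-Cd^{-2n'}\log L\). Apply Cartan's minimum modulus theorem \cite[Lecture~11]{Lev96} on a complex line through this point and \(\zeta_0\). It gives a circle \(\Gamma\) in that line, with center \(\zeta_0\) and radius at most \(d/20\), on which the same lower bound holds with a larger \(C\).

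Apply the inverse function theorem in the \(k\) variables belonging to \(F\). With \(\epsilon\) as stated, it gives points \(\tau(\zeta,\eta)\), for \(\zeta\in\Gamma\) and \(|\eta|<2\epsilon\), continuous in \((\zeta,\eta)\) and holomorphic in \(\eta\), such that
\[
\alpha(\tau(\zeta,\eta))=\alpha(\zeta)+\eta,\qquad\tau(\zeta,0)=\zeta,\qquad|\tau(\zeta,\eta)-\zeta|\leq d/100.
\]
Let \(u=p\circ\alpha\), and suppose that \(\zeta_0\in\B(a,d/100)\) with \(a\in\B_{r-d}\). Take \(g\) from Lemma~\ref{lem:local} for \(u\) on \(\B(a,d)\). The mean \(G(\eta)\) of \(g(\tau(\cdot,\eta))\) on \(\Gamma\) is holomorphic, and \(G(0)=g(\zeta_0)\). The submean inequality for \(p(\alpha(\cdot)+\eta)\) on \(\Gamma\) yields
\[
p(\alpha(\zeta_0)+\eta)\leq\re G(\eta)+Cd^{2-2n'}\sigma_u(a,d).
\]
Integrating against \(\lambda\), we obtain
\[
0\leq(p*\lambda-p)(\alpha(\zeta_0))\leq\re g(\zeta_0)-u(\zeta_0)+Cd^{2-2n'}\sigma_u(a,d).
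\]
The integral of this quantity over \(\B(a,d/100)\cap\B_{r-d}\) is at most \(Cd^2\sigma_u(a,d)\). Cover \(\B_{r-d}\) by such balls so that the balls \(\B(a,d)\) have bounded overlap, and sum.
\end{proof}

The required minor is supplied by induction on the dimension. Its lower bound involves only the coordinates under consideration, however large the others may be.

\begin{lemma}\label{lem:minor}
Assume Theorem~\ref{thm:koebe} in dimensions less than \(n\). Let \(\psi\) be an admissible ball, \(1\leq k\leq n\), and let \(\psi_{\leq k}\) have size at most \(L\), where \(L\geq3\). Then some \(k\times k\) minor \(F\) of \(D\psi_{\leq k}\) satisfies \(\sup_{\B_{1/4}}|F|\geq L^{-C}\).
\end{lemma}

\begin{proof}
For \(k=n\), this is part of admissibility. Let \(k<n\), let \(\mathbf F\) be the vector of all the minors, and put \(u=\log|\mathbf F|\) and \(\nu=-\max_{\cB_{1/4}}u\). It suffices to prove \(\nu\leq C\) under the assumption \(\nu\geq\log L\). Since \(u\leq C\log L\) on \(\B_{2/5}\), estimates \eqref{eq:harnack} and \eqref{eq:cutoff} give \(\mass_{1/4}(u)\leq C\nu\).

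Let \(\rho=c_2/\nu\), and call \(\zeta\in\B_{1/8}\) regular if \(\sigma_u(\zeta,\rho)\leq c_1\rho^{2n-2}\). Here \(c_1\) is a small constant, and \(c_2\) is small in terms of \(c_1\). By Fubini's theorem,
\[
\int_{\B_{1/8}}\int_0^{2\pi}\sigma_u(e^{\ii\theta}\zeta,2\rho)\,\dd\theta\,\dd\zeta\leq C\nu\rho^{2n}=Cc_2\rho^{2n-1}.
\]
The inner integral is at least \(c_1\rho^{2n-1}\) whenever the circle \(\{e^{\ii\theta}\zeta\}\) contains a point that is not regular. Thus some such circle consists of regular points. By the maximum principle, it contains a point \(\zeta_0\) with \(|\det D\psi(\zeta_0)|\geq1\).

Take \(g\) from Lemma~\ref{lem:local} for \(u\) on \(\B(\zeta_0,\rho)\). On \(\B(\zeta_0,\rho/4)\) we have \(|e^{-g}\mathbf F|\leq2\), and the mean of \(\bigl|\log|e^{-g}\mathbf F|\bigr|\) is at most \(Cc_1\). For small \(c_1\), Cauchy's estimates force \(|e^{-g}\mathbf F|\geq1/2\) at \(\zeta_0\). Hence one minor \(F\) satisfies \(|F|\geq c|\mathbf F|\) on \(\B(\zeta_0,c\rho)\). By Cramer's rule, the fibers of \(\psi_{\leq k}\) have bounded slope there over the \(n-k\) variables not belonging to \(F\). The fiber through \(\zeta_0\) therefore contains a holomorphic graph over a closed ball of radius \(c\rho\), centered at \(\zeta_0\).

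This graph is polynomially convex. By Lemma~\ref{lem:rational}, the last \(n-k\) coordinates of \(q\circ\psi\) embed it in \((\C^*)^{n-k}\) with rationally convex image. The Jacobian of \((\psi_{k+1},\ldots,\psi_n)\) along the graph is \(\pm\det D\psi/F\). Theorem~\ref{thm:koebe} in dimension \(n-k\) now gives \((c/\nu)^{n-k}e^\nu\leq C_{n-k}\), so \(\nu\leq C\).
\end{proof}

\subsection{Large translations}

\begin{proof}[Proof of Lemma~\ref{lem:propagation}]
Constants in this proof may depend on \(c_0\). Put \(W=\mass_r(p\circ\alpha)\), \(R=r-2d\), \(s=r-3d\), and
\[
u(\zeta,\eta)=p(\beta(\zeta),\gamma(\zeta)+\eta),\qquad
\bar u(\zeta,y)=\bar p(\beta(\zeta),\gamma(\zeta)+\ii y),
\]
for \(\eta\in\C^m\) and \(y\in\R^m\). For each \(\zeta\), the function \(\bar u(\zeta,\cdot)\) is convex or identically \(-\infty\). Let \(U_a(\eta)\) and \(\bar U_a(y)\) be the means of \(u\) and \(\bar u\) over \(|\zeta|=a\). Both increase with \(a\). The function \(U_a\) is periodic and plurisubharmonic, and the finite convex function \(\bar U_a\) is its average over real translations. Our aim is to bound
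\[
\phi=\bar U_s(0)-\bar U_{1/4}(0)\in[0,\infty).
\]

\step{Step 1: An almost affine majorant in the fiber.}
Let \(H\) be the Poisson integral of \(\bar u(\cdot,0)\) on \(\B_s\). There is a point \(\zeta_1\), \(|\zeta_1|=1/4\), with \(H(\zeta_1)-\bar u(\zeta_1,0)\leq\phi\). Let \(\xi_0\in\R^m\) be a subgradient of \(\bar u(\zeta_1,\cdot)\) at \(0\). We claim that there is \(c_1>0\) such that, for \(0<\theta\leq d\),
\begin{equation}\label{eq:majorant}
\bar u(\zeta,y)\leq H(\zeta)+\xi_0\cdot y+C\phi
\qquad\bigl(|\zeta|\leq s-\theta,\ |y_j|\leq c_1d^2\theta\mu_j\bigr).
\end{equation}

For \(\xi\in\R^m\), put \(p_\xi(z')=\inf_{y\in\R^m}(\bar p(z',\ii y)-\xi\cdot y)\), \(z'\in\C^l\). Since \(\bar p\) does not depend on the real parts of its last \(m\) variables, Kiselman's minimum principle \cite{Kis78} shows that \(p_\xi\) is plurisubharmonic or identically \(-\infty\). In the first case \(p_\xi\in\PP_l\), because \(p_\xi\leq\bar p(\cdot,0)\). Define
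\[
v_\xi=H-p_\xi\circ\beta-\xi\cdot\im\gamma
=H-\inf_y\bigl(\bar u(\cdot,y)-\xi\cdot y\bigr),\qquad
I(\xi)=\int_{\B_s}v_\xi.
\]
Each \(v_\xi\) is nonnegative and superharmonic, or identically \(+\infty\); we discard the latter values of \(\xi\). Since \(v_{\xi_0}(\zeta_1)\leq\phi\), estimate \eqref{eq:harnack} gives \(I(\xi_0)\leq C\phi\). Moreover,
\[
(\xi-\xi_0)\cdot\im\gamma-(p_{\xi_0}-p_\xi)\circ\beta=v_{\xi_0}-v_\xi,
\]
and \(\mass_{s-d}(p_\xi\circ\beta)\leq Cd^{-2}I(\xi)\) by \eqref{eq:cutoff}. Consequently
\[
\norm{\xi-\xi_0}_\alpha\leq Cd^{-2}\bigl(I(\xi)+I(\xi_0)\bigr).
\]
For \((\zeta,y)\) as in \eqref{eq:majorant}, Legendre duality, \eqref{eq:wide}, and \eqref{eq:harnack} give
\begin{align*}
\bar u(\zeta,y)-H(\zeta)-\xi_0\cdot y
&=\sup_\xi\bigl((\xi-\xi_0)\cdot y-v_\xi(\zeta)\bigr)\\
&\leq\sup_\xi\bigl(Cc_1\theta(I(\xi)+I(\xi_0))-c\,\theta I(\xi)\bigr).
\end{align*}
For small \(c_1\), this proves \eqref{eq:majorant}.

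\step{Step 2: The three-circles inequality.}
Set
\[
b=10m,\qquad t=\frac{\log2}{\log(2b/\epsilon)},\qquad\theta=\frac{td}4,\qquad
\delta=\frac1{d^2\theta\min_j\mu_j}.
\]
Then \(b=\epsilon^t(2b)^{1-t}\) and \(s\leq R^t(s-\theta)^{1-t}\), and \eqref{eq:wide} gives \(\delta/t\leq Cd\).

Let \(1/4\leq a\leq s-\theta\). Since \(\bar U_a(0)\geq H(0)-\phi\), estimate \eqref{eq:majorant} bounds the convex function \(\bar U_a(y)-\bar U_a(0)-\xi_0\cdot y\) above by \(C\phi\) for \(|y|\leq c_1/\delta\). This function vanishes at \(0\), so
\begin{equation}\label{eq:flat}
|\bar U_a(y)-\bar U_a(0)-\xi_0\cdot y|\leq C\delta\phi\qquad(|y|\leq3b).
\end{equation}

Put \(S(a,\rho)=U_a^{(\rho)}(0)\). It is an average of the functions \((a,\rho)\mapsto u(a\zeta,\rho\eta)\), which are plurisubharmonic for complex \(a,\rho\), and the average depends only on \(|a|\) and \(|\rho|\). Thus \(S\) is increasing in each variable and convex in \((\log a,\log\rho)\). Hence
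\begin{equation}\label{eq:three}
S(s,b)\leq t\,S(R,\epsilon)+(1-t)\,S(s-\theta,2b).
\end{equation}
We estimate the three terms separately.

Let \(\lambda\) be the distribution of \((0,\epsilon\eta)\), where \(\eta\in\C^m\) has density \(\chi\). By \eqref{eq:thick} and \eqref{eq:cutoff}, \(\mass_R((p*\lambda)\circ\alpha)\leq CW\). The spherical means of this function are \(S(a,\epsilon)\), so
\[
S(R,\epsilon)\leq S(1/4,\epsilon)+CW\leq S(1/4,b)+CW.
\]
Next, the measure \(\Delta U_{s-\theta}\) is periodic, and its mass over a full period box equals that of its average over real translations. By \eqref{eq:flat}, its mass on \(\B_{2b}\) is at most \(C\delta\phi\). Thus \eqref{eq:jensen} gives
\[
S(s-\theta,2b)\leq S(s-\theta,b)+C\delta\phi\leq S(s,b)+C\delta\phi.
\]
Finally, \(U_s-U_{1/4}\geq0\), and \(\B_{b/2}\) contains \([-\pi,\pi]^m+\ii[-1,1]^m\). Convexity of \(\bar U_s\) and \eqref{eq:flat} with \(a=1/4\) imply
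\[
S(s,b)-S(1/4,b)\geq c\int_{[-1,1]^m}(\bar U_s-\bar U_{1/4})\,\dd y\geq c\,(1-C\delta)\phi.
\]
Inserting these estimates in \eqref{eq:three} and dividing by \(t\), we obtain \(c\phi\leq CW+C\delta\phi/t\leq CW+Cd\phi\). For small \(d\), it follows that \(\phi\leq CW\).

\step{Step 3: The mass on the enlarged set.}
Use \eqref{eq:majorant} with \(\theta=d\) and \(y_j=d^4\mu_j\im\eta_j\), assuming \(d\leq c_1\). The function
\[
CW+H(\zeta)+\xi_0\cdot y-\bar p(\widehat\alpha(\zeta,\eta))
\]
is nonnegative and superharmonic on \(\B_{s-d}\subset\C^{n+m}\), and it is at most a constant times \(W\) at \((\zeta_1,0)\). Estimates \eqref{eq:harnack} and \eqref{eq:cutoff} finish the proof.
\end{proof}

\section{Reduction of rationally convex balls}\label{sec:reduction}

We begin by approximating small multiples of periodic potentials by logarithms of Laurent polynomials. An induction on the number of coordinates then alternates this approximation with Lemma~\ref{lem:propagation}. Iterating the resulting reduction proves Theorem~\ref{thm:koebe}.

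\subsection{From potentials to Laurent polynomials}

In the next lemma, the periods may be exponentially small in \(N\) without affecting the bound on \(t\).

\begin{lemma}\label{lem:polynomials}
Let \(N\geq C\) be an integer, and let \(\Lambda=\prod_{j=1}^k(2\pi/\mu_j)\Z\) with \(1\leq\mu_j\leq e^N\). Let \(Y\subset\{z\in\C^k:|\im z|\leq N\}\) be compact, and let \(p_1,p_2\) be \(\Lambda\)-periodic plurisubharmonic functions on \(\C^k\) with
\[
\sigma_{p_\nu}(z,1/N)\leq1\qquad(z\in Y,\ \nu=1,2).
\]
Put \(s=1/(100N)\). There are a number \(t\in[\exp(-N^C),1]\) and Laurent polynomials \(h_1,h_2\) in \(e^{\ii\mu_1z_1},\ldots,e^{\ii\mu_kz_k}\) such that
\[
\bigl|\log|h_\nu|-tp_\nu^{(s)}\bigr|\leq1\quad\text{on }Y,\qquad\nu=1,2.
\]
\end{lemma}

\begin{proof}
Put \(D=\{|\im z|<N+1\}\) and \(\delta=e^{-N^2}\).

\step{Step 1: Local holomorphic data.}
Take the grid with spacing \(2\pi/(\mu_jN^2)\) in \(\re z_j\) and \(1/N^2\) in \(\im z_j\). Let \((\chi_v)\) be a smooth partition of unity indexed by its vertices, consisting of translates of one product function supported in the cells adjacent to \(v\). Then \(|\nabla\chi_v|\leq e^{2N}\), and the supports have diameter at most \(C/N^2\). Call two vertices neighbors if their supports meet. We use only vertices with \(|\im v|\leq N+2\). Modulo \(\Lambda\), there are at most \(CN^{5k}\) of them, and each has at most \(C\) neighbors.

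Let \(p\) be either \(p_1\) or \(p_2\), and put \(\sigma_v=\sigma_p(v,4s)\). Lemma~\ref{lem:local} gives holomorphic functions \(g_v\), chosen compatibly with translation by \(\Lambda\), such that
\begin{equation}\label{eq:gv}
|p^{(s)}-\re g_v|\leq N^C\sigma_v\quad\text{on }\B(v,s).
\end{equation}
For neighbors \(v,v'\), put \(\theta_{vv'}=\im(g_v-g_{v'})(v)\). The Borel--Carath\'eodory inequality gives
\begin{equation}\label{eq:phases}
|g_v-g_{v'}-\ii\theta_{vv'}|\leq N^C(\sigma_v+\sigma_{v'})\quad\text{on }\B(v,s/2).
\end{equation}

\step{Step 2: Choice of the multiplier.}
The numbers \(\sigma_v\) and \(\theta_{vv'}\), for both functions together, form a list of length \(E\leq N^C\). Put \(Q=\lceil1/\delta\rceil^E\) and \(T=Q\delta^{-2}\). One of the disjoint intervals \((T^{j-1}/\delta,T^j/\delta)\), \(1\leq j\leq E+1\), contains no \(\sigma_v\). For this \(j\), Dirichlet's theorem on simultaneous approximation gives an integer \(1\leq a\leq Q\) such that, with \(t=aT^{-j}\), every \(t\theta_{vv'}\) lies within \(2\pi\delta\) of \(2\pi\Z\). We have \(\exp(-N^C)\leq t\leq\delta^2\). For each of the two functions, every vertex satisfies
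\[
t\sigma_v\leq\delta\qquad\text{or}\qquad t\sigma_v\geq1/\delta.
\]
Call it good or bad accordingly. From now on the two functions are treated separately.

\step{Step 3: An approximate solution.}
Define the periodic function \(F=\sum_{v\text{ good}}\chi_ve^{tg_v}\) on \(D\). If \(z\) lies in the support of no bad \(\chi_v\), the good functions sum to one near \(z\). Then \eqref{eq:gv} and \eqref{eq:phases} give, at \(z\),
\begin{equation}\label{eq:approximate}
\bigl||F|e^{-tp^{(s)}}-1\bigr|+|\bar\partial F|e^{-tp^{(s)}}\leq e^{CN}\delta.
\end{equation}
If \(z\) lies in the support of a bad \(\chi_v\), we still have \(|\bar\partial F|\leq e^{CN}e^{tp^{(s)}}\). In this case \eqref{eq:jensen} gives
\[
t\bigl(p^{(20s)}-p^{(s)}\bigr)(z)\geq ct\,\sigma_p(z,5s)\geq c/\delta.
\]
Hence \(|\bar\partial F|\leq e^{CN}\delta\,e^{tp^{(20s)}}\) throughout \(D\).

\step{Step 4: Correction to a holomorphic function.}
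The flat K\"ahler manifold \(D/\Lambda\) is Stein and has volume at most \(N^C\). The weight \(2tp^{(20s)}+|\im z|^2/N^2\) has Levi form at least \(c/N^2\), and its second term is bounded on \(D\). H\"ormander's estimate \cite[Chapter~VIII, \S6]{Dem12} gives a periodic function \(u\) with
\[
\bar\partial u=\bar\partial F,\qquad\int_{D/\Lambda}|u|^2e^{-2tp^{(20s)}}\leq e^{CN}\delta^2.
\]
Let \(z\in Y\). All vertices within distance \(s\) of \(z\) have \(\sigma_v\leq1\), so they are good and \eqref{eq:approximate} holds at \(z\). Let \(v\) be a nearest vertex and \(\rho=e^{-N}\). The ball \(\B(z,\rho)\) embeds in \(D/\Lambda\), and on it \(t|p^{(20s)}-\re g_v|\leq1\), by \eqref{eq:jensen} and \eqref{eq:gv}. Apply the standard interior estimate
\[
|G(z)|\leq C\rho^{-k}\norm{G}_{L^2(\B(z,\rho))}+C\rho\sup_{\B(z,\rho)}|\bar\partial G|
\]
to \(G=ue^{-tg_v}\). It gives \(|u(z)|\leq e^{CN}\delta\,e^{tp^{(s)}(z)}\). For large \(N\), the periodic holomorphic function \(h=F-u\) therefore satisfies \(\bigl|\log|h|-tp^{(s)}\bigr|\leq1/2\) on \(Y\). A sufficiently long partial sum of its Laurent series has the required property.
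\end{proof}

\subsection{Transport to a normal form}

Fix \(n\), and assume Theorem~\ref{thm:koebe} in all smaller dimensions. Write \(\log_j\) and \(\exp_j\) for the \(j\)-fold iterates of \(\log\) and \(\exp\). For a large parameter \(M\), put
\[
M_i=\log_iM,\qquad d=1/M_{n+1}.
\]
We write \(x\preceq M_i\) if \(x\leq\exp_j(2\log_jM_i)\) for some fixed index \(j\). This is used like \(O\)-notation: the indices in a conclusion, and the required lower bound on \(M\), depend only on \(n\) and on the indices in the hypotheses. For \(j\geq1\) and large \(y\), any fixed power of \(\exp_j(2\log_jy)\) is at most \(\exp_{j+1}(2\log_{j+1}y)\). Thus sums, products, and fixed powers preserve the relation. For \(x\geq1\) and \(0\leq i\leq n\),
\begin{equation}\label{eq:rules}
x\preceq M_i\iff\log x\preceq M_{i+1},\qquad\qquad 1/d\preceq M_{i+1}.
\end{equation}
In particular, if \(L\preceq M_i\) in Lemma~\ref{lem:thick}, then \(1/\epsilon\preceq M_i\).

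Put \(\kappa_0=2\) and \(\kappa_k=k(\kappa_{k-1}+5)+2\).

\begin{proposition}\label{prop:normal}
Let \(k,i\geq0\) with \(k+i\leq n\), and let \(M\) be sufficiently large. Let \(\psi\) be an admissible ball of radius \(r\) such that \(\psi_{\leq k}\) has size \(\preceq M_i\). Suppose that \(r'=r-\kappa_kd\geq2/3\).
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=2pt]
\item Restrictions and moves on the first \(k\) coordinates take \(\psi\) to an admissible ball \(\psi'\) of radius \(r'+2d\) with the following properties. There are a splitting \(k=l+m\), written \(\psi'_{\leq k}=\alpha=(\beta,\gamma)\), and numbers \(1\leq\mu_j\preceq M_i\), \(1\leq j\leq m\), such that \(\beta\) and all \(\gamma_j/\mu_j\) have size \(\preceq M_{i+1}\), and
\begin{equation}\label{eq:normal}
\mass_{r'+2d}(\overline{p'}\circ\widehat\alpha)\leq Cd^{-2}\mass_r(p\circ\psi_{\leq k})
\end{equation}
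for every \(p\in\PP_k\) and every transform \(p'\) of \(p\). If \(k=n\), then \(m=0\).
\item There is \(A\), with \(1\leq A\preceq M_i\), such that the following holds. If \(p_1,p_2\in\PP_k\) and \(\mass_r((p_1+p_2)\circ\psi_{\leq k})\leq1/A\), there are \(t\in[1/A,1]\) and a unit \(h\) for \(\psi_{\leq k}\) on \(\cB_{r'}\) with
\[
\norm{(t(p_1-p_2)-\log|h|)\circ\psi_{\leq k}}_{L^1(\B_{r'})}\leq C.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on \(k\). For \(k=0\), part (i) is trivial, and (ii) holds with \(t=A=1\) and \(h=e^{p_1-p_2}\). Let \(k\geq1\).

We prove (i) in stages \(l=0,1,\ldots\). At stage \(l\), the current ball has some radius \(\rho\). Its first \(k\) coordinates \(\alpha=(\beta,\gamma)\) have size \(\preceq M_i\), and its first \(l\) coordinates \(\beta\) have size \(\preceq M_{i+1}\). If \(l=k\), we stop; then \(\widehat\alpha=\alpha\) and \(\overline{p'}=p'\), so \eqref{eq:normal} is immediate. Suppose that \(m=k-l\geq1\).

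\step{Step 1: A reduced basis of characters.}
Choose \(L\), with \(M_i\leq L\preceq M_i\), bounding the size of \(\alpha\). Use the seminorm \eqref{eq:seminorm}, with \(\rho\) in place of \(r\), to define the norm
\[
\mathcal N(\xi)=\norm{\xi}_\alpha+L^{-m}|\xi|\leq CL|\xi|.
\]
There is a basis \(\xi^1,\ldots,\xi^m\) of \(\Z^m\) such that, with \(\mu_j=\mathcal N(\xi^j)\) in increasing order,
\begin{equation}\label{eq:basis}
\mathcal N\Bigl(\sum_ja_j\xi^j\Bigr)\geq c\max_j\mu_j|a_j|\qquad(a\in\R^m).
\end{equation}
Indeed, \(\mathcal N\) is comparable to a Euclidean norm, up to a dimensional factor. Hermite's reduction theorem \cite{Cas97} provides a basis whose product of lengths is at most \(C\) times the covolume. Each of its vectors is then at distance at least \(c\) times its length from the span of the others.

Express the standard basis as \(e_\nu=\sum_ja_{\nu j}\xi^j\). The matrix \((a_{\nu j})\) belongs to \(\mathrm{GL}_m(\Z)\), and \(\mu_j|a_{\nu j}|\leq CL\). Hence \(\mu_j\leq CL\) and \(|\xi^j|\leq CL^{m+1}\). If \(\mu_1\geq1\), Cramer's rule improves this to \(|\xi^j|\leq CL^{m-1}\). In that case the term \(L^{-m}|\xi|\) contributes at most \(CL^{-1}\max_j|a_j|\) to \eqref{eq:basis}, and can be absorbed.

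Replace \(\gamma\) by \((\xi^j\cdot\gamma)_j\). After this monomial move, \(\alpha\) still has size \(\preceq M_i\), we have \(\norm{e_j}_\alpha\leq\mu_j\), and
\begin{equation}\label{eq:diagonal}
\norm{\xi}_\alpha\geq c\max_j\mu_j|\xi_j|\qquad\text{if }\mu_1\geq1.
\end{equation}
By Lemmas~\ref{lem:minor} and~\ref{lem:thick}, \(\alpha\) is \(\epsilon\)-thick with \(1/\epsilon\preceq M_i\). Put
\[
\Theta=d^{-4}\log^2(1/\epsilon),\qquad\text{so that}\qquad 1\leq\Theta\preceq M_{i+1}.
\]

\step{Step 2: Construction of the shear.}
Fix \(j\), and put \(W=\mu_j+1\). Choose \(p_1,p_2\in\PP_l\) for which the expression in \eqref{eq:seminorm}, with \(\xi=e_j\), is at most \(W\). The function \(v=(p_1-p_2)\circ\beta\) has \(L^1(\B_{\rho-4d})\) norm at most \(L'\), where \(3\leq L'\preceq M_i\).

Apply part (ii) for the pair \((l,i+1)\) at radius \(\rho-4d\). Let \(A_0\preceq M_{i+1}\) be its constant, and put \(\rho'=\rho-(4+\kappa_l)d\). For each \(0<\tau\leq1/(A_0W)\), applying it to \(\tau p_1,\tau p_2\) gives \(t\in[\tau/A_0,\tau]\) and a unit \(h\) for \(\beta\) on \(\cB_{\rho'}\) with
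\[
\norm{tv-\log|h|\circ\beta}_{L^1(\B_{\rho'})}\leq C.
\]
Start with the remainder \(x=1\). As long as \(x>1/L'\), take \(\tau=\min\{x,1/(A_0W)\}\) and replace \(x\) by \(x-t\). Each step either subtracts at least \(1/(A_0^2W)\) or multiplies \(x\) by at most \(1-1/A_0\). The process thus ends after at most \(A_0^2W+A_0\log L'+2\) steps. The product \(h_j\) of the units obtained satisfies
\[
\norm{\im\gamma_j-\log|h_j|\circ\beta}_{L^1(\B_{\rho'})}\leq C(A_0^2W+A_0\log L').
\]
The function inside the norm is the imaginary part of the sheared coordinate \(\gamma_j'=\gamma_j-\ii\log(h_j\circ\beta)\). It is harmonic, so the mean value property and \eqref{eq:rules} give
\begin{equation}\label{eq:sheared}
\sup_{\B_{\rho'-d}}\frac{|\im\gamma_j'|}{\mu_j+1}\preceq M_{i+1}.
\end{equation}
We restrict to radius \(\rho'-d\) and apply the shear defined by \(h_1,\ldots,h_m\).

\step{Step 3: The alternative.}
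If \(\mu_1\leq\Theta\), then \eqref{eq:sheared} shows that \(\gamma_1'\) has size \(\preceq M_{i+1}\), and that all \(\gamma_j'\) have size \(\preceq M_i\). We pass to stage \(l+1\).

If \(\mu_1>\Theta\), we stop. By \eqref{eq:diagonal}, Lemma~\ref{lem:propagation} applies at radius \(\rho\) to the map \(\alpha\) before the shear. The shear commutes with translations of the last \(m\) variables. By \eqref{eq:transform}, it changes \(\bar p\circ\widehat\alpha\) only by the pluriharmonic function \(a\log|P|\circ\beta\). Since earlier transforms did not change the Laplacian of the pullback, \eqref{eq:normal} follows. The size bounds follow from \eqref{eq:sheared}.

This second case cannot occur when \(k=n\). Indeed, let \(\alpha\) be the ball before the shear, let \(K=q(\alpha(\cB_\rho))\), and let \(S\) be any polynomial without zeros on \(K\). Lemma~\ref{lem:propagation}, applied to \(p=\log|S|\), shows that the plurisubharmonic function \(\bar p\circ\widehat\alpha\) is harmonic near the origin, hence pluriharmonic. As \(\widehat\alpha\) is a submersion, \(\Delta\bar p\) vanishes near \(\alpha(0)\). This measure is the average of the translates of \(\Delta p\geq0\), so \(S\) has no zero on the circle \(q(\alpha(0)+\R e_n)\). By rational convexity, that circle lies in \(K\). But \(K\) is contractible, and the circle is not contractible in \(X\).

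There are at most \(k\) stages with a shear, and each costs at most \((\kappa_{k-1}+5)d\) in radius. Restriction to radius \(r'+2d\) completes the proof of (i).

\step{Step 4: Approximation in the normal form.}
Let \(p_1,p_2\in\PP_k\), and now put \(W=\mass_r((p_1+p_2)\circ\psi_{\leq k})\). By Lemma~\ref{lem:moves}, it suffices to find the unit for \(\psi'_{\leq k}\) and the transforms \(p_1',p_2'\). Divide the last \(m\) target variables by \(\mu_1,\ldots,\mu_m\). In these variables, write \(\alpha\) and \(\widehat\alpha\) for the two maps in (i), and \(p\) for either transform. Thus \(p\) has periods \(2\pi\) in the first \(l\) variables and \(2\pi/\mu_j\) in the others, and
\[
\widehat\alpha(\zeta,\eta)=\alpha(\zeta)+(0,d^4\eta)
\]
has size \(\preceq M_{i+1}\). Put \(Y=\alpha(\cB_{r'})\).

Among the \(k\times k\) minors of \(D\widehat\alpha\) are the \(l\times l\) minors of \(D\beta\) multiplied by \(d^{4m}\); for \(l=0\) the empty minor is \(1\). Lemma~\ref{lem:minor} for \(\beta\) and Lemma~\ref{lem:thick} show that \(\widehat\alpha\) is \(\epsilon_1\)-thick with \(1/\epsilon_1\preceq M_{i+1}\). Combining \eqref{eq:jensen}, \eqref{eq:thick}, and \eqref{eq:normal}, we get
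\[
\int_{\B_{r'+d}}\sigma_{\bar p}\bigl(\widehat\alpha(\zeta,\eta),\epsilon_1/4\bigr)\,\dd\zeta\,\dd\eta\leq CW.
\]
By Cauchy's estimates, there is \(\rho_1\leq d\), with \(1/\rho_1\preceq M_{i+1}\), such that \(\widehat\alpha\) maps \(\B((\zeta,0),\rho_1)\) into \(\B(\alpha(\zeta),\epsilon_1/8)\) for all \(\zeta\in\cB_{r'}\). Also, the real translations of length at most \(\epsilon_1/16\) make up a fraction at least \(c\epsilon_1^m\) of a period box. Hence, for \(z\in Y\),
\[
\sigma_p(z,\epsilon_1/16)\leq C\epsilon_1^{-m}\sigma_{\bar p}(z,\epsilon_1/8)
\leq C\epsilon_1^{-m}\rho_1^{-2(n+m)}W.
\]
We can therefore choose an integer \(N\), independent of \(p_1,p_2\), with \(M_{i+1}\leq N\preceq M_{i+1}\) and
\begin{equation}\label{eq:N}
\mu_j\leq e^N,\qquad|\im z|\leq N,\qquad\sigma_p(z,1/N)\leq NW\qquad(z\in Y).
\end{equation}

Put \(s=1/(100N)\). Lemma~\ref{lem:minor} for \(\psi'_{\leq k}\), the bounds \(\mu_j\preceq M_i\), and Lemma~\ref{lem:thick} show that \(\alpha\) is \(\epsilon_2\)-thick for some \(\epsilon_2\leq s\) with \(1/\epsilon_2\preceq M_i\). Use \eqref{eq:thick} for \(p^{(\epsilon_2)}-p\), and \eqref{eq:jensen} and \eqref{eq:N} for \(p^{(s)}-p^{(\epsilon_2)}\). This gives
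\begin{equation}\label{eq:smoothing}
\norm{(p^{(s)}-p)\circ\alpha}_{L^1(\B_{r'})}\leq C\epsilon_2^{-2k}NW.
\end{equation}
Set \(A=\exp(N^C)+\epsilon_2^{-2k}N\), with the exponent from Lemma~\ref{lem:polynomials}. By \eqref{eq:rules}, \(A\preceq M_i\). If \(W\leq1/A\), then \eqref{eq:N} allows us to apply that lemma to the two transforms. It gives \(t\in[1/A,1]\) and Laurent polynomials \(h_1,h_2\) in \(w_1,\ldots,w_k\) without zeros on \(Y\). By \eqref{eq:smoothing}, the unit \(h=h_1/h_2\) satisfies (ii).
\end{proof}

\subsection{The Koebe inequality}

\begin{proof}[Proof of Theorem~\ref{thm:koebe}]
We argue by induction on \(n\); for \(n=1\) nothing is assumed. Write \(f=q\circ\psi\) near \(\cB_1\). Then
\[
|\det D\psi(0)|=|\det Df(0)|/|f_1(0)\cdots f_n(0)|.
\]
We may suppose that this number is at least one, so that \(\psi\) is an admissible ball of radius \(1\).

Apply Proposition~\ref{prop:normal}\,(i) with \(k=n\) and \(i=0\). For large \(M\), it replaces an admissible ball of size \(M\) and radius \(r\geq3/4\) by one of radius at least \(r-\kappa_n/\log_{n+1}M\) and size \(M'\preceq\log M\), with the same value of \(|\det D\psi(0)|\). The index implicit in the last bound depends only on \(n\). Hence there is \(M_*\), depending only on \(n\), such that this replacement is possible for all \(M\geq M_*\), with
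\[
M'\leq\exp_{n+1}\bigl(\tfrac12\log_{n+1}M\bigr),\qquad\text{and}\qquad
\frac{2\kappa_n}{\log_{n+1}M_*}\leq\frac14.
\]
Repeat the replacement as long as the size is at least \(M_*\). From one repetition to the next, \(\log_{n+1}M\) is at least halved. Thus the process is finite, and the total loss of radius at any time is at most \(2\kappa_n/\log_{n+1}M_*\leq1/4\). We end with a ball of radius at least \(3/4\) and size less than \(M_*\). Cauchy's estimates bound its Jacobian at the origin by \(CM_*^n\), which proves \eqref{eq:koebe}.
\end{proof}

\section{Automorphisms and Fatou--Bieberbach domains}\label{sec:applications}

\subsection{Invariance of the Haar form}

The argument is the usual invariance of an extremal volume \cite{Eis70}, with the competing maps restricted to holomorphically convex balls.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(i) and (ii)]
Let \(\mathcal F\) be the family of injective holomorphic maps \(f\) from neighborhoods of \(\cB_1\) to \(X\) for which \(f(\cB_1)\) is \(\OO(X)\)-convex. It contains the affine maps onto small balls. By Lemma~\ref{lem:rational} and Theorem~\ref{thm:koebe},
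\[
V=\sup_{f\in\mathcal F}\frac{|\det Df(0)|}{|f_1(0)\cdots f_n(0)|}
\]
is finite and positive. Translations of the group \(X\) preserve \(\mathcal F\) and \(\omega\). For any \(x\in X\), the supremum is therefore unchanged if we require \(f(0)=x\).

Let \(\Phi:X\to X\) be injective with Runge image, and write \(\Phi^*\omega=J\omega\). Holomorphically convex compact subsets of the Stein Runge domain \(\Phi(X)\) are \(\OO(X)\)-convex, so \(\Phi\circ f\in\mathcal F\) whenever \(f\in\mathcal F\). It follows that \(|J(x)|V\leq V\) for every \(x\). By Liouville's theorem on the covering space, \(J\) is a constant with \(0<|J|\leq1\). Integration over the unit torus, which generates \(H_n(X,\Z)\cong\Z\), identifies \(J\) with the integer by which \(\Phi\) acts on this group. Thus \(J=\pm1\), proving (i).

The flow of a complete holomorphic vector field consists of automorphisms and starts at the identity. By (i) and continuity it preserves \(\omega\), which proves (ii). The divergence-free fields form a closed Lie subalgebra that does not contain \(w_1^2\,\partial/\partial w_1\). Hence \(X\) does not have the density property.
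\end{proof}

\begin{corollary}\label{cor:equivariant}
Let \(F\) be a holomorphic automorphism of \(\C^n\), \(n\geq2\). If \(F\) commutes with the translations by \(2\pi\Z^n\), then \(\det DF\equiv1\). If instead \(F(w)=(w_1e^{g_1(w)},\ldots,w_ne^{g_n(w)})\) with entire functions \(g_j\), then \(\det DF=e^{g_1+\cdots+g_n}\).
\end{corollary}

\begin{proof}
In the first case \(F\) descends to an automorphism of \(X\), and in the second it restricts to one. This automorphism is homotopic to the identity, so the constant \(J\) in the preceding proof equals \(1\). Both formulas restate the invariance of \(\omega\).
\end{proof}

\subsection{Omitted hyperplanes}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(iii)]
Suppose that \(F\) maps \(\C^n\) biholomorphically onto a Runge domain in \(X\). For every \(R>0\), the set \(F(\cB_R)\) is \(\OO(X)\)-convex, hence rationally convex. Theorem~\ref{thm:koebe}, applied to \(\zeta\mapsto F(R\zeta)\), gives \(R^n|\det DF(0)|\leq C_n|F_1(0)\cdots F_n(0)|\). This fails for large \(R\).
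\end{proof}

\begin{corollary}\label{cor:FB}
Let \(H_1,\ldots,H_n\subset\C^n\), \(n\geq2\), be affine complex hyperplanes whose intersection is a single point. Every Runge domain in \(\C^n\) that is biholomorphic to \(\C^n\) meets \(H_1\cup\cdots\cup H_n\). This applies to the basin of every attracting fixed point of an automorphism of \(\C^n\).
\end{corollary}

\begin{proof}
After an affine change of coordinates, the \(H_j\) are the coordinate hyperplanes. A Runge domain in \(\C^n\) that omits them is also Runge in \(X\), so Theorem~\ref{thm:main}\,(iii) applies. An attracting basin is biholomorphic to \(\C^n\) \cite[Appendix]{RR88}. It is Runge, being an increasing union of images of an ellipsoid under automorphisms.
\end{proof}

\begin{thebibliography}{DGWX26}

\bibitem[And00]{And00} E.~Anders\'en, \emph{Complete vector fields on \((\C^*)^n\)}, Proc. Amer. Math. Soc. \textbf{128} (2000), 1079--1085.

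\bibitem[AL92]{AL92} E.~Anders\'en and L.~Lempert, \emph{On the group of holomorphic automorphisms of \(\C^n\)}, Invent. Math. \textbf{110} (1992), 371--388.

\bibitem[Cas97]{Cas97} J.~W.~S.~Cassels, \emph{An Introduction to the Geometry of Numbers}, Classics in Mathematics, Springer, 1997.

\bibitem[Dem12]{Dem12} J.-P.~Demailly, \emph{Complex Analytic and Differential Geometry}, Institut Fourier, Grenoble, 2012.

\bibitem[DGWX26]{DGWX26} Y.-H.~Du, B.~Guo, P.-C.~Wang and S.-Y.~Xie, \emph{Periodic transport and Oka complements in \(\C^n\)}, arXiv:2609.28089.

\bibitem[DS95]{DS95} J.~Duval and N.~Sibony, \emph{Polynomial convexity, rational convexity, and currents}, Duke Math. J. \textbf{79} (1995), 487--513.

\bibitem[Eis70]{Eis70} D.~A.~Eisenman, \emph{Intrinsic measures on complex manifolds and holomorphic mappings}, Mem. Amer. Math. Soc. \textbf{96} (1970).

\bibitem[FK22]{FK22} F.~Forstneri\v c and F.~Kutzschebauch, \emph{The first thirty years of Anders\'en--Lempert theory}, Anal. Math. \textbf{48} (2022), 489--544.

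\bibitem[Gue99]{Gue99} V.~Guedj, \emph{Approximation of currents on complex manifolds}, Math. Ann. \textbf{313} (1999), 437--474.

\bibitem[KK17]{KK17} S.~Kaliman and F.~Kutzschebauch, \emph{Algebraic (volume) density property for affine homogeneous spaces}, Math. Ann. \textbf{367} (2017), 1311--1332.

\bibitem[Kis78]{Kis78} C.~O.~Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. \textbf{49} (1978), 137--148.

\bibitem[Lev96]{Lev96} B.~Ya.~Levin, \emph{Lectures on Entire Functions}, Transl. Math. Monogr. 150, Amer. Math. Soc., 1996.

\bibitem[Nis84]{Nis84} Y.~Nishimura, \emph{Applications holomorphes injectives de \(\C^2\) dans lui-m\^eme qui exceptent une droite complexe}, J. Math. Kyoto Univ. \textbf{24} (1984), 755--761.

\bibitem[Nis86]{Nis86} Y.~Nishimura, \emph{Applications holomorphes injectives \`a jacobien constant de deux variables}, J. Math. Kyoto Univ. \textbf{26} (1986), 697--709.

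\bibitem[RR88]{RR88} J.-P.~Rosay and W.~Rudin, \emph{Holomorphic maps from \(\C^n\) to \(\C^n\)}, Trans. Amer. Math. Soc. \textbf{310} (1988), 47--86.

\bibitem[Sto07]{Sto07} E.~L.~Stout, \emph{Polynomial Convexity}, Progr. Math. 261, Birkh\"auser, 2007.

\bibitem[Var01]{Var01} D.~Varolin, \emph{The density property for complex manifolds and geometric structures}, J. Geom. Anal. \textbf{11} (2001), 135--160.

\bibitem[Wol08]{Wol08} E.~F.~Wold, \emph{A Fatou--Bieberbach domain in \(\C^2\) which is not Runge}, Math. Ann. \textbf{340} (2008), 775--780.

\end{thebibliography}
\end{document}
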